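\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\Prob}{\mathbb P}
\newcommand{\len}{\operatorname{len}}

\title{A characterisation of the unavoidable sets of cycle lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set $S$ of positive integers is \emph{unavoidable} if every graph of sufficiently large average degree has a cycle whose length lies in $S$. We prove that $S$ is unavoidable if and only if its even elements form an infinite sequence $\sigma_1<\sigma_2<\cdots$ with $\sigma_{i+1}\le K^{\sigma_i}$ for some constant $K$. The best previous sufficient condition was $\sigma_{i+1}\le\exp(\sigma_i^{1/10})$, due to Liu and Montgomery, who suggested that the exponent $1/10$ might be replaced by $1-o(1)$.

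We deduce the characterisation from the following theorem. Every graph of large average degree $d$ contains cycles of all even lengths in $[C\log\ell/\log d,\,\ell]$ for some $\ell\ge cd$, where $c,C>0$ are absolute constants. Both bounds are optimal up to the constants. The proof is self-contained and does not use sublinear expanders.
\end{abstract}

\section{Introduction}

All graphs are finite and simple, and logarithms are natural. Call a set $S$ of positive integers \emph{unavoidable} if there is a $d$ such that every graph of average degree at least $d$ contains a cycle whose length is in $S$. Which sets are unavoidable? Bipartite graphs show that only the even elements of $S$ matter, and graphs of large girth show that there must be infinitely many of them.

\subsection*{Previous results}

Bollob\'as~\cite{Bol} proved a conjecture of Burr and Erd\H os that every infinite arithmetic progression containing even numbers is unavoidable. Erd\H os asked whether some set of density zero is unavoidable, and in particular whether the powers of $2$ are. Verstra\"ete~\cite{Ver} answered the first question positively, without giving an explicit set. Sudakov and Verstra\"ete~\cite{SV} showed that an $n$-vertex graph which avoids an increasing even sequence with $\sigma_{i+1}=O(\sigma_i)$ has average degree at most $e^{O(\log^*n)}$.

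Liu and Montgomery~\cite[Theorem 1.1]{LM} proved that every graph of large average degree $d$ contains cycles of all even lengths in
\begin{equation}\label{eq:LM}
[\log^8\ell,\ \ell]\qquad\text{for some }\ \ell\ge \frac{d}{10\log^{12}d}.
\end{equation}
Hence every increasing even sequence with $\sigma_{i+1}\le\exp(\sigma_i^{1/10})$ is unavoidable~\cite[Corollary 1.3]{LM}, and so are the powers of $2$. In the other direction, a sequence with $\sigma_{i+1}=2(i+1)^{\sigma_i}$ is not unavoidable (see~\cite{SV,LM}).

Liu and Montgomery left this gap open. They suggested that their corollary may hold with $1/10$ replaced by $1-o(1)$, and explained why their method cannot go beyond $1/3$~\cite[Sections 1.1 and 2.4.4]{LM}. To my knowledge, neither the lower end of the interval in~\eqref{eq:LM} nor the growth condition has been improved since. See Montgomery's survey~\cite[Section 5]{Mon}, and the recent work of Milojevi\'c, Montgomery, Pokrovskiy and Sudakov~\cite{MMPS} on the harmonic sum of cycle lengths, which builds on~\cite{LM}.

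\subsection*{New results}

\begin{theorem}\label{thm:interval}
There are absolute constants $c,C,d_0>0$ with the following property. If $G$ has average degree at least $d\ge d_0$, then there is an integer $\ell\ge cd$ such that $G$ contains a cycle of every even length in
\[
\left[\,C\,\frac{\log\ell}{\log d},\ \ell\,\right].
\]
\end{theorem}

Both the bound on $\ell$ and the lower end of the interval are optimal up to the constants (see Section~\ref{sec:end}). The theorem determines the unavoidable sets completely.

\begin{theorem}\label{thm:char}
A set $S$ of positive integers is unavoidable if and only if its even elements form an infinite sequence $\sigma_1<\sigma_2<\cdots$ such that
\[
K:=\max\Big\{\sigma_1,\ \sup_{i\ge1}\sigma_{i+1}^{1/\sigma_i}\Big\}<\infty .
\]
In that case average degree at least $K^{C'}$ forces a cycle with length in $S$, where $C'$ is an absolute constant, while average degree at least $K/20$ does not.
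\end{theorem}

So the exponent $1/10$ can be replaced by $1$. For example, the tower sequence $2,4,16,65536,\dots$, given by $\sigma_{i+1}=2^{\sigma_i}$, is unavoidable.

\subsection*{Method and credits}

Our proof shares two ideas with the paper of Kuang and Wang~\cite{KW}, who removed a polylogarithmic factor from a theorem of Haslegrave, Hyde, Kim and Liu~\cite{HHKL} on Ramsey goodness of cycles. Their lemmas assume that the complement of the host graph omits a multipartite graph, so here the ideas have to be implemented differently.

The first idea is \emph{variable-rate expansion}. Take a threshold which is linear plus a convex correction, and consider a minimal object exceeding it. The surplus from splitting the object then gives expansion, at a rate depending on where it is split. In~\cite{KW} the threshold is a function of the number of parts of a multipartite graph. We use a threshold $\theta_t$ for the probability of a random walk of length $t$, where $\log\theta_t$ is proportional to $-t-\sqrt t$. This gives a length $s$ and many pairs of vertices joined by well-spread families of paths of length $s$ (Section~\ref{sec:heavy}).

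The second idea, which we adapt from~\cite{KW}, is to build a cycle from a \emph{protected switcher}, whose length can be tuned exactly, and a \emph{free path}, whose length is adjusted in coarse steps without disturbing the switcher. Switchers generalise the adjusters of~\cite{LM,HHKL}. Our switcher has only six switches and length $O(s)$ (Section~\ref{sec:switch}). Our free path can be given any length up to $d^{\Omega(s)}$, with error at most $2s$ (Section~\ref{sec:free}).

Several other known devices are used. The recursive definition of good and admissible walks is a weighted form of one due to Conlon, Janzer and Lee~\cite{CJL}. Lemma~\ref{lem:scale} uses Rosenfeld's counting method~\cite{Ros}, and Lemma~\ref{lem:colour} uses colour-coding~\cite{AYZ}. The extremal choice in Lemma~\ref{lem:switch} is like the one used to find spread families in~\cite{ALWZ}. The free path is found by a version of the Gy\'arf\'as path argument~\cite{Gya}. Everything needed is proved below.

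Sections~\ref{sec:heavy}--\ref{sec:free} contain the ingredients for the following statement. It is proved in Section~\ref{sec:end}, together with Theorems~\ref{thm:interval} and~\ref{thm:char}.

\begin{theorem}\label{thm:tech}
There is a constant $d_1$ such that the following holds. If $G$ is bipartite with minimum degree at least $d\ge d_1$, then there is an integer $s>100$ such that $G$ contains a cycle of every even length in
\[
\big[\,14s,\ 10^{-23s}\max\{d,d^{s/600}\}\,\big].
\]
\end{theorem}

\section{Heavy pairs}\label{sec:heavy}

Until Theorem~\ref{thm:tech} is proved, $G$ is a bipartite graph with $m$ edges and minimum degree at least $d$. The phrase ``$d$ is large'' always means that $d$ exceeds an absolute constant. We write $[k]=\{1,\dots,k\}$. Walks are directed, their length is their number of edges, and a subwalk consists of consecutive vertices.

Put $\pi(v)=\deg(v)/2m$. For a walk $W=v_0\dots v_t$, let
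\[
p(W)=\prod_{i=0}^{t-1}\frac1{\deg(v_i)},\qquad \mu(W)=\pi(v_0)\,p(W).
\]
All weights are extended to sets by summation. Thus $p(W)$ is the probability that the simple random walk from $v_0$ follows $W$, and $p$ is multiplicative under concatenation. For each $t$, $\mu$ is a probability measure on the walks of length $t$, and it is invariant under reversal. Define
\[
\theta_t=d^{-(t+\sqrt t)/200}\qquad(t\ge1).
\]

\begin{definition}
Walks of length $0$ or $1$ are \emph{good}. For $t\ge2$ we proceed recursively.
\begin{itemize}
\item A walk of length $t$ is \emph{admissible} if all its proper subwalks are good. Let $\cA_t(x,y)$ be the set of admissible walks of length $t$ from $x$ to $y$.
\item An ordered pair $(x,y)$ of distinct vertices is \emph{$t$-heavy} if $p(\cA_t(x,y))>\theta_t$ or $p(\cA_t(y,x))>\theta_t$.
\item A walk in $\cA_t(x,y)$ is \emph{good} if $x\ne y$ and $(x,y)$ is not $t$-heavy.
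\end{itemize}
\end{definition}

By induction, goodness and admissibility are preserved by reversal. Subwalks of good walks are good. It follows that good walks are paths, and so are admissible walks with distinct ends.

Let $g_t(x,y)$ be the total $p$-weight of the good walks of length $t$ from $x$ to $y$. Then
\begin{equation}\label{eq:g}
g_t(x,y)\le\min\{\theta_t,1/d\}\qquad(t\ge1).
\end{equation}
Indeed, \emph{all} walks of length $t$ from $x$ to $y$ have total $p$-weight at most $1/d$, as one sees by conditioning on the first $t-1$ steps. The bound $\theta_t$ holds by definition for $t\ge2$, and $1/d\le\theta_1$.

\begin{lemma}\label{lem:scale}
There is an integer $s>100$ such that
\[
\sum_{(x,y)\ s\text{-heavy}}\mu(\cA_s(x,y))\ge400^{-s}.
\]
\end{lemma}

\begin{proof}
If an $s$-heavy pair exists, then $\theta_s<1/d$, so $s>100$. It therefore suffices to find $s\ge2$ satisfying the inequality. Suppose there is none. We will find arbitrarily long good walks.

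Let $b_t(x)$ be the sum of $p(\cA_t(x,y))$ over all $y$ such that $(x,y)$ is $t$-heavy. By assumption, $\sum_x\pi(x)b_t(x)<400^{-t}$ for all $t\ge2$. Let $B$ be the set of vertices $x$ with $b_t(x)>20^{-t}$ for some $t\ge2$. Markov's inequality gives $\pi(B)\le\sum_{t\ge2}20^{-t}<1/4$.

Delete $B$, and then repeatedly delete any vertex $v$ having fewer than $\deg(v)/4$ remaining neighbours. Here $\deg$ still denotes the degree in $G$. At most $2m\pi(B)+\sum_v\deg(v)/4<m$ edges are lost. So there is a nonempty set $U$, disjoint from $B$, such that each $v\in U$ has at least $\deg(v)/4$ neighbours in $U$.

An admissible walk that is not good either is closed or joins a heavy pair. By~\eqref{eq:g}, for $j\ge2$,
\[
p(\cA_j(x,x))\le\sum_{y\in N(x)}\frac{g_{j-1}(y,x)}{\deg(x)}\le\theta_{j-1}.
\]
Hence, for $x\in U$, the walks of length $j$ from $x$ that are admissible but not good have total $p$-weight at most $20^{-j}+\theta_{j-1}$.

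Fix $x_0\in U$. Let $Z_t$ be the total $p$-weight of the good walks of length $t$ that start at $x_0$ and stay in $U$. We show by induction that $Z_{t+1}\ge Z_t/5$. This holds for $t=0$, since $Z_0=1$ and $Z_1\ge1/4$.

Let $t\ge1$. The one-step extensions within $U$ of the walks counted by $Z_t$ have total weight at least $Z_t/4$. Suppose such an extension is not good, and take its shortest final segment that is not good. This segment has some length $j\ge2$. It is admissible, because each of its proper subwalks is a shorter final segment or a subwalk of the original good walk. The initial segment preceding it is counted by $Z_{t+1-j}$, and $Z_{t+1-j}\le5^{j-1}Z_t$ by induction. Therefore
\[
Z_{t+1}\ge\frac{Z_t}4-\sum_{j=2}^{t+1}5^{j-1}Z_t\,(20^{-j}+\theta_{j-1})
\ge Z_t\Big(\frac14-\frac1{60}-\sum_{j\ge1}\big(5d^{-1/200}\big)^j\Big)\ge\frac{Z_t}5,
\]
as $d$ is large.

So $Z_t>0$ for all $t$. This is impossible, since good walks are paths and $G$ is finite.
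\end{proof}

Fix $s$ as in Lemma~\ref{lem:scale}, and let $H$ be the set of $s$-heavy pairs. For $(x,y)\in H$, put $\omega(x,y)=\mu(\cA_s(x,y))$, and let $\nu_{xy}$ be $\mu$ conditioned on $\cA_s(x,y)$. Thus $\omega(H)\ge400^{-s}$, and $\nu_{xy}$ is a distribution on $x$--$y$ paths of length $s$.

We will use the following observation twice. Let $(X_i)$ be a finite sequence of random vertices with $\Prob(X_i=v)\le\beta_i$ for all $i$ and $v$. Let $(X_i')$ be an independent copy of the whole sequence. Then
\begin{equation}\label{eq:collide}
\Prob(X_i=X_j'\text{ for some }i,j)\le\sum_{i,j}\min\{\beta_i,\beta_j\}\le\Big(\sum_i\sqrt{\beta_i}\Big)^2 .
\end{equation}

The next lemma is the reason for the term $\sqrt t$ in $\theta_t$. Note that $s$ may be arbitrarily large compared with $d$.

\begin{lemma}\label{lem:spread}
If $(x,y)\in H$, then two independent samples from $\nu_{xy}$ share an internal vertex with probability at most $1/100$.
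\end{lemma}

\begin{proof}
Reversal takes $\nu_{xy}$ to $\nu_{yx}$, so we may assume that $p(\cA_s(x,y))>\theta_s$. Let $v_0\dots v_s$ have distribution $\nu_{xy}$. Let $0<i<s$ and $j=\min\{i,s-i\}$. Since
\[
\sqrt s-\sqrt{s-j}=\frac{j}{\sqrt s+\sqrt{s-j}}\le\frac{\sqrt j}2,
\]
every vertex $v$ satisfies
\[
\Prob(v_i=v)\le\frac{g_i(x,v)\,g_{s-i}(v,y)}{p(\cA_s(x,y))}
\le\frac{\theta_i\theta_{s-i}}{\theta_s}
=d^{-(\sqrt j+\sqrt{s-j}-\sqrt s)/200}\le d^{-\sqrt j/400}.
\]
By~\eqref{eq:collide}, the probability in question is at most $\big(2\sum_{j\ge1}d^{-\sqrt j/800}\big)^2$. This bound does not depend on $s$, and it tends to $0$ as $d\to\infty$.
\end{proof}

We now reserve separate vertex classes for the different parts of the cycle. Given a partition $V(G)=V_0\cup V_1\cup\dots\cup V_9$, let $\cP_i(x,y)$ be the set of paths in $\cA_s(x,y)$ whose internal vertices all lie in $V_i$.

\begin{lemma}\label{lem:colour}
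There are a partition $V(G)=V_0\cup\dots\cup V_9$ and a set $E_0\subseteq H\cap(V_0\times V_0)$ such that $\omega(E_0)\ge10^{-12s}$ and
\[
\nu_{xy}(\cP_i(x,y))\ge10^{-9s}\qquad\text{for all }(x,y)\in E_0\text{ and }i\in[9].
\]
\end{lemma}

\begin{proof}
Put each vertex into one of the ten classes, uniformly and independently. For $(x,y)\in H$, let
\[
F(x,y)=\mathbf 1[x,y\in V_0]\prod_{i=1}^9\nu_{xy}(\cP_i(x,y))\ \in[0,1].
\]
Take independent samples $P_1,\dots,P_9$ from $\nu_{xy}$, independently of the partition. The expectation of $F(x,y)$ is the probability that $x,y\in V_0$ and that the interior of $P_i$ lies in $V_i$ for each $i$. By Lemma~\ref{lem:spread}, the nine paths are internally disjoint with probability at least $1-36/100$. So the expectation is at least $\frac12\cdot10^{-9(s-1)-2}\ge2\cdot10^{-9s}$.

Fix a partition with $\sum_{(x,y)\in H}\omega(x,y)F(x,y)\ge2\cdot10^{-9s}\omega(H)$, and let $E_0$ be the set of pairs with $F(x,y)\ge10^{-9s}$. Then $\omega(E_0)\ge10^{-9s}\omega(H)\ge10^{-12s}$. For a pair in $E_0$, every factor of $F(x,y)$ is at least $10^{-9s}$.
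\end{proof}

Fix this partition and the set $E_0$. Define
\[
\tau=10^{-22s},\qquad D=\max\{d,d^{s/600}\},\qquad L=\Big\lfloor\frac{\tau D}{10s}\Big\rfloor .
\]
We may assume that $d^{1/600}\ge10^{24}$, and then
\begin{equation}\label{eq:L}
L\ge\frac{\tau D}{20s}\ge10^{-23s}D\ge10^s .
\end{equation}
By~\eqref{eq:g},
\begin{equation}\label{eq:far}
g_t(x,y)\le1/D\qquad\text{for all $x,y$ and all }t\ge s/3 .
\end{equation}
Call a set $E\subseteq E_0$ \emph{rich} if $\omega(E)\ge10^{-13s}$, and write $\cP_i(E)=\bigcup_{(x,y)\in E}\cP_i(x,y)$. By Lemma~\ref{lem:colour},
\begin{equation}\label{eq:rich}
\mu(\cP_i(E))\ge10^{-9s}\omega(E)\ge\tau\qquad\text{for all rich $E$ and all }i\in[9].
\end{equation}

\section{The switcher}\label{sec:switch}

Suppose that two paths of length $s$ from $x$ agree for $a\ge1$ steps and are disjoint afterwards. Their other ends are then joined by a path of length $2(s-a)$ that avoids $x$. This is our switch. We show that it can be realised for most values of $a$ up to $h:=\lfloor s/2\rfloor$.

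\begin{definition}
Let $E\subseteq E_0$, $i\in[9]$ and $(x,y)\in E$. An integer $a\in[h]$ is \emph{$(E,i)$-available at $(x,y)$} if the following holds. For every set $Z$ of at most $2L$ vertices, there are a vertex $y'\notin Z$ with $(x,y')\in E$ and a $y$--$y'$ path of length $2(s-a)$ whose internal vertices all lie in $V_i$.
\end{definition}

Availability is preserved when $E$ is enlarged.

\begin{lemma}\label{lem:switch}
Let $E$ be rich, let $i\in[9]$, and let $A\subseteq[h]$ satisfy $|A|\ge s/10$. Then some $a\in A$ is $(E,i)$-available at some pair in $E$.
\end{lemma}

\begin{proof}
Let $\cB=\cP_i(E)$. For a walk $W$ of length at most $s$, let $f(W)$ be the probability that continuing $W$ by simple random walk to length $s$ gives a member of $\cB$. For every $t$ between the length of $W$ and $s$, the value $f(W)$ is a weighted average of $f$ over the extensions of $W$ of length $t$.

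List $A$ as $a_0<\dots<a_{k-1}$, and put $a_k=s$. Let $M=10^{230}$, so that $M^k\ge10^{23s}>1/\tau$. Choose $j\in\{0,\dots,k\}$ and a walk $W$ of length $a_j$ to maximise $M^{-j}f(W)$. By~\eqref{eq:rich}, some walk of length $a_0$ has $f\ge\tau$, so the maximum is at least $\tau$. Hence $f(W)\ge\tau$. Also $j<k$, because $f\le1$. Put $a=a_j\in A$.

Let $W'$ extend $W$ by $t$ steps, where $1\le t\le s-a$. The least $j'$ with $a_{j'}\ge a+t$ satisfies $j'\le j+t$. By maximality, every walk of length $a_{j'}$ has $f\le M^tf(W)$. Averaging gives
\begin{equation}\label{eq:max}
f(W')\le M^tf(W).
\end{equation}

Let $P=v_0\dots v_s$ be a random member of $\cB$ beginning with $W$, chosen with probability proportional to $\mu$. For $1\le t\le s-a$ and any vertex $v$,
\[
\Prob(v_{a+t}=v)=\sum_Q p(Q)\,\frac{f(WQ)}{f(W)},
\]
where $Q$ runs over the walks of length $t$ from the last vertex of $W$ to $v$. If $f(WQ)>0$, then $Q$ is a subwalk of an admissible walk. It is a proper subwalk since $a\ge1$, so it is good. Thus~\eqref{eq:g} and~\eqref{eq:max} give
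\begin{equation}\label{eq:near}
\Prob(v_{a+t}=v)\le M^t\theta_t\le\big(Md^{-1/200}\big)^t .
\end{equation}
For $t=s-a\ge s/2$ we may instead use~\eqref{eq:far} and $f(WQ)/f(W)\le1/\tau$, which give
\begin{equation}\label{eq:endpoint}
\Prob(v_s=v)\le\frac1{\tau D}.
\end{equation}

Let $P'=v_0'\dots v_s'$ be an independent copy of $P$. Since $d$ is large, \eqref{eq:collide} and~\eqref{eq:near} show that $\{v_{a+1},\dots,v_s\}$ and $\{v'_{a+1},\dots,v'_s\}$ are disjoint with probability at least $1/2$. Fix an outcome of $P$ for which this holds with probability at least $1/2$ over $P'$. Let $(x,y)=(v_0,v_s)\in E$.

Now let $|Z|\le2L$. By~\eqref{eq:endpoint}, $\Prob(v_s'\in Z)\le2L/(\tau D)<1/2$. So there is an outcome of $P'$ for which the two sets are disjoint and $y':=v_s'\notin Z$. Since $P'\in\cB$ starts at $x$, we have $(x,y')\in E$. Finally,
\[
v_s\dots v_{a+1}\,v_a\,v'_{a+1}\dots v'_s
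\]
is a $y$--$y'$ path of length $2(s-a)$. Its internal vertices lie in $V_i$, because $a\ge1$.
\end{proof}

\begin{proposition}\label{prop:switcher}
There are a rich set $E$ and an integer $r\equiv s\pmod2$ with $7s\le r\le11s$ such that the following holds. For every $(x,y)\in E$, every set $Z$ of at most $L$ vertices, and every $k\in\{r,r+2,\dots,r+2s\}$, there is an $x$--$y$ path of length $k$ whose internal vertices all lie in $(V_0\setminus Z)\cup V_1\cup\dots\cup V_7$.
\end{proposition}

\begin{proof}
We define $E_0\supseteq E_1\supseteq\dots\supseteq E_6$ and $J_1,\dots,J_6\subseteq[h]$. Given $E_{i-1}$, classify its pairs by their sets of $(E_{i-1},i)$-available integers. Let $E_i$ be a class of largest $\omega$-weight, and let $J_i$ be its set of available integers. There are at most $2^h$ classes at each step, so
\[
\omega(E_i)\ge2^{-6h}\cdot10^{-12s}\ge10^{-13s}.
\]
Thus each $E_i$ is rich. We take $E=E_6$.

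We have $|[h]\setminus J_i|<s/10$. Otherwise Lemma~\ref{lem:switch} would give some $a\in[h]\setminus J_i$ that is $(E_i,i)$-available, and hence $(E_{i-1},i)$-available, at a pair in $E_i$. This contradicts the definition of $J_i$.

Put $q=\lfloor s/4\rfloor$. An integer $n$ with $|n-h-1|\le q$ has at least $h-q\ge s/5$ representations $n=a+a'$ with $(a,a')\in[h]^2$. Fewer than $s/5$ of these have $a\notin J_1$ or $a'\notin J_2$. So $J_1+J_2$ contains $2q+1$ consecutive integers, and likewise so do $J_3+J_4$ and $J_5+J_6$. Hence $J_1+\dots+J_6$, which is a subset of $[3s]$, contains $6q+1\ge s+1$ consecutive integers. It follows that the numbers
\[
13s-2(a_1+\dots+a_6),\qquad a_i\in J_i,
\]
include $r,r+2,\dots,r+2s$ for some $r\equiv s\pmod 2$ with $7s\le r\le11s$.

Given $(x,y)$, $Z$ and $k$, choose $a_i\in J_i$ with $k=13s-2\sum_ia_i$. Put $y_6=y$. For $i=6,5,\dots,1$ in turn, we have $(x,y_i)\in E_i$, so $a_i$ is $(E_{i-1},i)$-available at $(x,y_i)$. Apply this with the set $Z\cup\{y_i,\dots,y_6\}$, which has size at most $L+6\le2L$. We obtain a vertex $y_{i-1}$ outside this set with $(x,y_{i-1})\in E_{i-1}$, and a $y_i$--$y_{i-1}$ path of length $2(s-a_i)$ with interior in $V_i$. Finally, join $y_0$ to $x$ by a path from $\cP_7(x,y_0)$, which is nonempty by Lemma~\ref{lem:colour}.

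The vertices $x,y_0,\dots,y_6$ are distinct and lie in $V_0$. The interiors of the seven paths lie in the seven different classes $V_1,\dots,V_7$. So their union is an $x$--$y$ path, and its length is $s+\sum_i2(s-a_i)=k$.
\end{proof}

\section{The free path}\label{sec:free}

Call the vertices of $V_8$ \emph{red} and those of $V_9$ \emph{blue}. The free path goes out along red vertices and returns along blue vertices and vertices of $V_0$. We modify it by moves that increase its length by at most $2s$. A move may shorten it by any amount, which does no harm as long as some sequence of moves makes it long.

\begin{proposition}\label{prop:free}
Every rich set $E$ contains a pair with the following property. For every integer $k$ with $s\le k\le L$, the two vertices of the pair are joined by a path in $G[V_0\cup V_8\cup V_9]$ whose length lies in $[k,k+2s]$.
\end{proposition}

\begin{proof}
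The \emph{ports} of a path $v_0\dots v_s\in\cP_8(E)$ are the ordered pairs $(v_0,v_1)$ and $(v_s,v_{s-1})$. For a nonempty family $\cC\subseteq\cP_8(E)$, let $\Pi(\cC)$ be the set of ports of its members. Regard $\cC$ as the edge set of a multigraph on $\Pi(\cC)$, in which each path joins its two ports. The words \emph{connected} and \emph{component} refer to this multigraph. Define the \emph{density} of $\cC$ by
\[
\rho(\cC)=\frac{2m\,\mu(\cC)}{|\Pi(\cC)|}.
\]
The components partition both the paths and the ports, so some component of $\cC$ has density at least $\rho(\cC)$. Put $\delta=2s/D$, and note that $(L+1)\delta\le4sL/D<\tau$.

\begin{claim}\label{cl:delete}
Suppose $\rho(\cC)>\delta$, and let $w\in V(G)$. Then the family of paths in $\cC$ that avoid $w$ is nonempty and has a component of density at least $\rho(\cC)-\delta$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{cl:delete}.}
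Let $s/2\le j\le s$, and consider the paths in $\cC$ with a given first port $(v_0,v_1)$ and with $v_j=w$. In each of them $v_1\dots v_j$ is good, and $j-1\ge s/3$. By~\eqref{eq:far}, their total $\mu$-weight is at most
\[
\frac{g_{j-1}(v_1,w)}{2m}\le\frac1{2mD}.
\]
For $0\le j<s/2$ the same bound holds with the last port given, by reversal. Summing over positions and ports, the paths in $\cC$ through $w$ have total $\mu$-weight at most
\[
\frac{(s+1)|\Pi(\cC)|}{2mD}\le\frac{\delta\,|\Pi(\cC)|}{2m}.
\]
Deleting these paths creates no new ports. So the remaining family is nonempty and has density at least $\rho(\cC)-\delta$, and the claim follows.

\medskip
\noindent\textbf{Choice of the pair.}
There are at most $2m$ ports, so $\rho(\cP_8(E))\ge\tau$ by~\eqref{eq:rich}. Let $\cC^*$ be a component of $\cP_8(E)$ of density at least $\tau$, and let $y$ be an end of some path in $\cC^*$. By Claim~\ref{cl:delete}, the paths in $\cC^*$ avoiding $y$ have a component $\cC_0$ with $\rho(\cC_0)\ge\tau-\delta$.

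Since $\cC^*$ is connected and $\cC_0\ne\cC^*$, some path $P_0\in\cC^*\setminus\cC_0$ has a port in $\Pi(\cC_0)$. This path contains $y$, as otherwise it would belong to the component $\cC_0$. Since $y\in V_0$, it is an end of $P_0$. Let $x$ be the other end. No port in $\Pi(\cC_0)$ involves $y$, so it is the port of $P_0$ at $x$ that lies in $\Pi(\cC_0)$. One of $(x,y)$ and $(y,x)$ belongs to $E$, and this is the required pair.

For each path in $\cC_0$, say from $x'$ to $y'$, choose a path in $\cP_9(x',y')$. Let $\Gamma$ be the union of the chosen paths. Then $\Gamma$ is a connected subgraph of $G[V_0\cup V_9]$. It contains the ends of all paths in $\cC_0$, including $x$, and it does not contain $y$.

\medskip
\noindent\textbf{States and moves.}
A \emph{state} is a pair $(R,z)$ such that
\begin{itemize}
\item $R$ is a path starting at $y$, and all its other vertices are red;
\item $(z,u)\in\Pi(\cC_0)$, where $u$ is the last vertex of $R$.
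\end{itemize}
We call $(z,u)$ the port of the state. Follow $R$, then the edge $uz$, and then a shortest $z$--$x$ path in $\Gamma$. As $R$ and $\Gamma$ are disjoint, this is a $y$--$x$ path in $G[V_0\cup V_8\cup V_9]$. Its length is
\[
\lambda(R,z)=\len(R)+1+\operatorname{dist}_\Gamma(z,x),
\]
where $\len(R)$ is the length of $R$. The \emph{initial state} is $(P_0-x,\,x)$, with the path directed away from $y$. It has $\lambda=s$.

Let $(R,z)$ be a state with port $(z,u)$, and let $P\in\cC_0$ have ports $(z,u)$ and $(z',u')$. We define the \emph{move along $P$}. Let $v$ be the first vertex of $R$ that lies on $P$. It exists because $u$ lies on $P$. Since $P$ avoids $y$, the vertex $v$ is red, so it is internal to $P$. Let $R'$ follow $R$ from $y$ to $v$, and then follow $P$, in the appropriate direction, from $v$ to $u'$. By the choice of $v$, this is a path. The move leads to the state $(R',z')$.

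We have $\len(R')\le\len(R)+s$ and $\operatorname{dist}_\Gamma(z,z')\le s$. Therefore
\begin{equation}\label{eq:step}
\lambda(R',z')\le\lambda(R,z)+2s .
\end{equation}
A state is \emph{reachable} if a sequence of moves leads to it from the initial state.

\begin{claim}\label{cl:long}
For each $0\le n\le L$ there are a connected family $\cC_n\subseteq\cC_0$ with $\rho(\cC_n)\ge\tau-(n+1)\delta$ and a reachable state $(R,z)$ with port in $\Pi(\cC_n)$, such that $R$ begins with $n+1$ vertices lying on no path of $\cC_n$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{cl:long}.}
For $n=0$, take $\cC_0$ and the initial state. Suppose that $\cC_n$ and $(R,z)$ are given, with $n<L$. The last vertex of $R$ lies on a path of $\cC_n$. Let $w$ be the first vertex of $R$ that does so, and let $R_w$ be the initial segment of $R$ ending at $w$. Then $R_w$ has at least $n+2$ vertices.

We have $\rho(\cC_n)\ge\tau-L\delta>\delta$. So Claim~\ref{cl:delete} gives a connected family $\cC_{n+1}\subseteq\cC_n$ whose paths avoid $w$, with $\rho(\cC_{n+1})\ge\tau-(n+2)\delta$. No vertex of $R_w$ lies on a path of $\cC_{n+1}$.

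Since $\cC_n$ is connected, a sequence of moves along paths of $\cC_n$ leads from $(R,z)$ to a state with port in $\Pi(\cC_{n+1})$. No path of $\cC_n$ meets $R_w-w$, so each of these moves keeps $R_w$ as an initial segment. The resulting state proves the claim for $n+1$.

\medskip
By Claim~\ref{cl:long} with $n=L$, some sequence of moves leads from the initial state, where $\lambda=s$, to a state with $\lambda>L$. Given $s\le k\le L$, take the first state in this sequence with $\lambda\ge k$. Either it is the initial state and $\lambda=k=s$, or~\eqref{eq:step} gives $\lambda\le k+2s$.
\end{proof}

\section{Proofs of the theorems}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Take $E$ and $r$ from Proposition~\ref{prop:switcher}, and then $(x,y)\in E$ from Proposition~\ref{prop:free}. By~\eqref{eq:L}, it suffices to find a cycle of every even length $n$ with $14s\le n\le L$.

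We have $s\le n-r-2s\le L$. So there is an $x$--$y$ path $Q$ in $G[V_0\cup V_8\cup V_9]$ whose length $\lambda$ satisfies
\[
n-r-2s\le\lambda\le n-r .
\]
Since $G$ is bipartite and $x,y$ are joined by a path of length $s$, we have $\lambda\equiv s\equiv r\pmod2$. Hence $n-\lambda\in\{r,r+2,\dots,r+2s\}$. Also $Q$ has at most $n\le L$ vertices. Proposition~\ref{prop:switcher} with $Z=V(Q)$ now gives an $x$--$y$ path of length $n-\lambda$ that is internally disjoint from $Q$. The two paths form a cycle of length $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
The graph $G$ has a bipartite subgraph of average degree at least $d/2$, and hence one of minimum degree at least $d/4$. Apply Theorem~\ref{thm:tech} to this subgraph. We obtain $s>100$ and cycles of all even lengths in $[14s,\ell]$, where
\[
\ell=\big\lfloor10^{-23s}\max\{d/4,(d/4)^{s/600}\}\big\rfloor .
\]
Choose $d_0\ge4d_1$ so that $10^{-23}(d/4)^{1/600}\ge2d^{1/1000}$ for all $d\ge d_0$. Then $\ell\ge d^{s/1000}$, and so
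\[
14s\le14000\,\frac{\log\ell}{\log d}.
\]
If $s\ge1000$, then $\ell\ge d$. If $s<1000$, then $\ell\ge10^{-23000}d/8$. The theorem follows with $C=14000$ and $c=10^{-23000}/8$.
\end{proof}

For the converse statements we use a standard greedy construction, in the spirit of Erd\H os and Sachs~\cite{ES}.

\begin{lemma}\label{lem:girth}
For all integers $k,g\ge2$ there is a bipartite graph with $2k^g$ vertices, average degree at least $k/4$, and no cycle of length at most $g$.
\end{lemma}

\begin{proof}
On $2k^g$ vertices, take an edge-maximal graph with maximum degree at most $k$ and no cycle of length at most $g$. Any two vertices of degree less than $k$ are at distance at most $g-1$, since otherwise they could be joined. So there are at most $1+k+\dots+k^{g-1}\le k^g$ such vertices, and the average degree is at least $k/2$. Take a spanning bipartite subgraph with at least half of the edges.
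\end{proof}

This also shows that Theorem~\ref{thm:interval} is optimal up to the constants. For an integer $d$, take $k=4d$ and any $g$. Every cycle length $\ell$ of the resulting graph is at most $(8d)^g$, and all its cycles have length greater than $g\ge\log\ell/\log(8d)$. So the lower end of the interval has the right order. The bound $\ell\ge cd$ has the right order because $K_{d,d}$ has no cycle longer than $2d$.

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Suppose that $S$ has infinitely many even elements and that $K<\infty$. Since $K\ge\sigma_1\ge2$, there is an absolute constant $C'$ such that
\[
d:=K^{C'}\ge\max\{d_0,\ \sigma_1/c,\ K^C\}.
\]
Let $G$ have average degree at least $d$, and take $\ell\ge cd\ge\sigma_1$ from Theorem~\ref{thm:interval}. Choose $i$ with $\sigma_i\le\ell<\sigma_{i+1}$. Then $\ell<K^{\sigma_i}$, so
\[
C\,\frac{\log\ell}{\log d}\le\frac{\log\ell}{\log K}<\sigma_i\le\ell .
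\]
Hence $G$ contains a cycle of length $\sigma_i$.

Conversely, if $S$ has only finitely many even elements, apply Lemma~\ref{lem:girth} with $g$ larger than all of them and $k$ arbitrary. This shows that $S$ is not unavoidable.

Now suppose that $S$ has infinitely many even elements, and put $K_0=\sup_i\sigma_{i+1}^{1/\sigma_i}$. For every integer $k\ge2$ with $2k<K_0$, there is an $i$ with $\sigma_{i+1}>(2k)^{\sigma_i}\ge2k^{\sigma_i}$. Lemma~\ref{lem:girth} with $g=\sigma_i$ gives a graph of average degree at least $k/4$ whose cycle lengths are all even and strictly between $\sigma_i$ and $\sigma_{i+1}$. It has no cycle with length in $S$. So $S$ is not unavoidable if $K_0=\infty$.

It remains to find, for finite $K$, a graph of average degree at least $K/20$ with no cycle length in $S$. If $K\le20$, take a single edge. If $K=\sigma_1>20$, take the complete bipartite graph with $\sigma_1/2-1$ vertices on each side. If $K=K_0>20$, use the previous paragraph with $k=\lfloor K/3\rfloor\ge K/4$.
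\end{proof}

\end{document}
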